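\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ga}{\Gamma}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Curves with symmetries beyond the stable range]
{The homology of moduli spaces of curves with symmetries beyond the stable range}
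\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Catanese, L\"onne and Perroni proved that the homology of the moduli space of curves with an action of a finite group $G$, and with one tangentially framed orbit, stabilizes when the genus $g'$ of the quotient curve grows.

We show, for every finite group $G$, that each component of this space has the same rational homology as the moduli space of the quotient curves in all degrees $q\leq g'-|G|-2$. For large $g'$ this goes well beyond the stable range $q\leq \frac23(g'-1)$. The bound does not depend on the branching, the framed orbit can be omitted, and the slope $1$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

This article compares the homology of the moduli spaces of curves having a given finite symmetry group $G$ with the homology of the moduli spaces of the quotient curves.

Let $\fM^n_{g',r}$ be the moduli space of curves $C'$ of genus $g'$ with $n+r$ labelled points, the last $r$ of which carry a nonzero tangent vector. Its rational homology is that of the mapping class group $\Ga^n_{g',r}$. Harer's theorem \cite{harer}, with the range found by Boldsen and Randal-Williams (see \cite{wahl}), says that for $r\geq 1$
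\begin{equation}\label{harer}
H_q(\Ga^n_{g',r})\cong H_q(\Ga^n_{g'+1,r})\qquad\text{for } g'\geq \tfrac32 q+1 .
\end{equation}

Let $\fM^n_{g',r}(G)$ be the moduli space of curves $C$ with a faithful action of $G$, together with such a marking of $C'=C/G$ which includes all the branch points. The $r$ tangent vectors correspond to \emph{tangentially framed orbits}. The space $\fM^n_{g',r}(G)$ is a finite covering of $\fM^n_{g',r}$ in the orbifold sense. One may also choose points of $C$ above some of the marked points; our results hold for all these variants.

The components of $\fM^n_{g',r}(G)$ stabilize as $g'$ grows, by work of Dunfield and Thurston \cite{DT} and of Catanese, L\"onne and Perroni \cite{CLP16}. In \cite{CLP25} the latter authors treat the higher homology for $r=1$. They consider
\[
M^n(q)_{g'}:=H_q\bigl(\Ga^n_{g',1},\ZZ\langle G^{2g'+n}\rangle\bigr),
\]
where $G^{2g'+n}$ is the set of Hurwitz vectors, and the operator $U$ which adds a handle with trivial monodromy.

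\begin{theo}[Catanese--L\"onne--Perroni]\label{clp}
There are constants $\tilde A(R)\geq 1$, $A(R)$ and $A(M^n(0))$ such that $U\colon M^n(q)_{g'}\to M^n(q)_{g'+1}$ is an isomorphism for
\[
g'\geq (8\tilde A(R)+1)q+\tilde A(R)+5A(R)+A(M^n(0))+2 .
\]
\end{theo}

The first two constants depend on $G$. The third is the largest degree in which $U$ has a kernel or a cokernel on $M^n(0)$.

The closest other results are due to Putman. For $n=0$ he proved that the homology of the stabilizer of a Hurwitz vector is stable for $g'\geq(|G|+2)q+2|G|+2$ \cite[Theorem C]{P1}. He also proved that the abelian level subgroups have the same rational homology as the mapping class group, in a range where $g'$ is quadratic in $q$ \cite{P2}. All these ranges lie inside the range \eqref{harer}.

Let $\ell(G)\leq\log_2|G|$ be the maximal length of a chain of subgroups of $G$, and set
\[
c(G):=\Bigl\lfloor \frac{|G|+\ell(G)+5}{2}\Bigr\rfloor\ \leq\ |G|+2 .
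\]
The main result is the following.

\begin{theo}\label{main}
Let $G$ be a finite group, let $n,r\geq 0$, and let $\fN$ be a connected component of $\fM^n_{g',r}(G)$. Then
\[
H_q(\fN,\QQ)\longrightarrow H_q(\fM^n_{g',r},\QQ)
\]
is an isomorphism for every $q\leq g'-c(G)$.
\end{theo}

The theorem includes the unframed case $r=0$. For large $g'$ it covers degrees between $\frac23g'$ and $g'-c(G)$, where the homology of $\fM^n_{g',r}$ is neither stable nor known. In the setting of Theorem \ref{clp} it gives the following.

\begin{cor}\label{cor}
For $q\leq g'-c(G)$ there are isomorphisms, compatible with genus stabilization,
\[
M^n(q)_{g'}\otimes\QQ\ \cong\ M^n(0)_{g'}\otimes H_q(\Ga^n_{g',1},\QQ).
\]
In particular $U\otimes\QQ$ is an isomorphism on $M^n(q)_{g'}\otimes\QQ$ for
\[
g'\geq\max\bigl\{\tfrac32q+1,\ q+c(G),\ A(M^n(0))+1\bigr\}.
\]
\end{cor}

So, for $q$ large, stabilization holds rationally in exactly the range \eqref{harer}. The corollary also describes the kernel and the cokernel of $U$ outside that range. For example, when $n=0$ they inherit the rational secondary stability of slope $\frac45$ proved for $\Ga_{g',1}$ in \cite{GKRW}.

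The coefficient of $g'$ in Theorem \ref{main} cannot be increased. For $G=\ZZ/2$ the theorem holds for $q\leq g'-4$, and on the other hand we have:

\begin{prop}\label{sharp}
Let $G=\ZZ/2$ and let $g'\geq3$ be odd. For the component of $\fM^2_{g',0}(G)$ formed by the coverings branched at both points, the map of Theorem \ref{main} is not injective in degree $g'$. For the corresponding component of $\fM^1_{g',1}(G)$, it is not injective in some degree $q\leq g'$.
\end{prop}

We do not know the best value of the constant $c(G)$. Unlike Theorem \ref{clp}, our comparison concerns rational homology only.

Theorem \ref{main} follows from a statement about surfaces with boundary.

\begin{theo}\label{technical}
Let $\Sigma$ be a compact connected oriented surface of genus $g$, with nonempty boundary and with a base point on each boundary component. Let $P\to\Sigma$ be a connected unramified $G$-covering with a chosen lift of each base point, and let $\Ga_P\subset\Ga(\Sigma)$ be its stabilizer in the mapping class group. Then $H_q(\Ga_P,\QQ)\to H_q(\Ga(\Sigma),\QQ)$ is an isomorphism for $q\leq g-c(G)$.
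\end{theo}

The proof never stabilizes the genus. We show that adding a branch point is injective on homology in degrees $q\leq g-c(G)$. We then show that a class which vanishes in the homology of $\Ga(\Sigma)$ dies once enough branch points have been added.

In section two we prove the geometric input: a complex of arcs with prescribed lift to $P$ is highly connected, with slope $1$ in the genus. The idea of using only those parts of the surface on which the monodromy is trivial is taken from \cite{P1}. In section three we deduce the injectivity. Section four treats coverings with many branch points, starting from a theorem of Landesman and Levy \cite{LL1}. Section five contains the proof of the main theorem, and section six that of Proposition \ref{sharp}.

\subsection{Notation}
From now on $g$ is the genus of the quotient surface. We put $\ell:=\ell(G)$ and
\[
c_0:=\bigl\lfloor(|G|+\ell-1)/2\bigr\rfloor=c(G)-3 .
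\]
Homology has rational coefficients, and $\HH$ denotes hyperhomology. Surfaces are compact, connected and oriented, and mapping classes fix the boundary pointwise. A $G$-covering is a principal $G$-bundle, with $G$ acting on the left. We write $Y\hq\sD$ for a homotopy quotient.

A subgroup of finite index always induces a surjection on rational homology, by transfer. So only injectivity is at issue in the statements above.

\section{Complexes of arcs in a covering}

\subsection{Filtrations}
For a simplicial complex $K$, let $C(K)$ be the augmented chain complex, \emph{graded by the number of vertices}. The empty simplex has degree $0$. For a chain complex $C$ let $h(C)$ be the least degree in which it has nonzero homology, and put $h(K):=h(C(K))\geq0$. If $K$ is $m$-connected, then $h(K)\geq m+2$.

We use a homological form of the bad simplex argument (compare \cite{HV}). Suppose that each simplex $\sigma$ has a \emph{bad part} $\sigma^b\subseteq\sigma$, and that $\sigma\mapsto\sigma^b$ preserves inclusions and is idempotent. For $\tau=\tau^b$, let $K_\tau$ be the complex of simplices $\rho$ disjoint from $\tau$ such that $\rho\cup\tau\in K$ and $(\rho\cup\tau)^b=\tau$. Filter $C(K)$ by $|\sigma^b|$. The graded pieces are sums of the complexes $C(K_\tau)$, shifted up by $|\tau|$. Hence
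\begin{align}
h(K)&\geq\min_\tau\bigl(|\tau|+h(K_\tau)\bigr),\label{F1}\\
h(K_\emptyset)&\geq\min\Bigl\{h(K),\ \min_{\tau\neq\emptyset}\bigl(|\tau|+h(K_\tau)\bigr)-1\Bigr\}.\label{F2}
\end{align}

\subsection{Admissible systems}
Throughout this section $\Sigma$ is a surface of genus $g$ with nonempty boundary, and $P\to\Sigma$ is a connected $G$-covering.

Arcs have their endpoints at marked points of $\partial\Sigma$, and are taken up to isotopy relative to the endpoints. A \emph{system} is a set of arcs which are disjoint except at their endpoints. We write $\Sigma_\sigma$ for the surface cut along the system $\sigma$. In $\Sigma_\sigma$ each marked point splits into \emph{corners}, and the arcs which can be added to $\sigma$ are identified with arcs between corners. Lifts of marked points are inherited by their corners.

If $\Sigma_\sigma$ is connected, its genus is at least $g-|\sigma|$. It is at least $g-|\sigma|+1$ if some arc of $\sigma$ joins two different boundary components.

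\begin{defin}
A system $\sigma$ is \emph{admissible} if the restriction of $P$ to $\Sigma_\sigma$ is connected.
\end{defin}

\begin{lemma}\label{depth}
Let $\Delta_0,\Delta_1\subset\partial\Sigma$ be disjoint nonempty finite sets. Put $w:=2g+r'$, where $r'$ is the number of boundary components meeting $\Delta_0\cup\Delta_1$. The complex $K'$ of admissible systems of arcs from $\Delta_0$ to $\Delta_1$ satisfies $h(K')\geq w-1-\ell$.
\end{lemma}

\begin{proof}
Let $K\supset K'$ be the complex of all systems from $\Delta_0$ to $\Delta_1$ with connected complement. By Harer's theorem, $K$ is $(w-3)$-connected \cite[Theorem 4.8]{wahl}. Cutting along $\sigma\in K$ lowers $w$ by $|\sigma|$. So the link of $\sigma$ has $h\geq w-|\sigma|-1$.

For a subgroup $H\subset G$ and elements $x_1,\dots,x_p\in G$, let $D(H;x_1,\dots,x_p)$ be the subcomplex of the augmented chains of a simplex spanned by the sets $J\subset\{1,\dots,p\}$ with $\langle H,\,x_i\ (i\notin J)\rangle=G$. Let $\ell_H$ be the maximal length of a chain of subgroups from $H$ to $G$. We claim that
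\[
h(D(H;x_1,\dots,x_p))\geq p-\ell_H .
\]
This is clear for $p=0$. The sets $J\not\ni p$ span $D(\langle H,x_p\rangle;x_1,\dots,x_{p-1})$, and the quotient is $D(H;x_1,\dots,x_{p-1})$ shifted up by $1$. If $x_p\in H$, the whole complex is the cone of an isomorphism. Otherwise $\ell_{\langle H,x_p\rangle}<\ell_H$, and the claim follows by induction.

For $\sigma\in K$, let $H$ be the monodromy group of $\Sigma_\sigma$. Let $x_i$ be the monodromy of a loop which crosses the $i$-th arc once and misses the others. The admissible faces of $\sigma$ span $D(H;x_1,\dots,x_{|\sigma|})$, so they form a complex with $h\geq|\sigma|-\ell$.

Now consider the double complex spanned by the flags
\[
\rho\subseteq\sigma_0\subsetneq\dots\subsetneq\sigma_j,\qquad \rho\in K',\ \sigma_i\in K,
\]
placed in degree $|\rho|+j$; empty simplices are allowed. For fixed $\rho$ we get the chains of a poset with a least element. So the total complex is quasi-isomorphic to $C(K')$. Filter it by $|\sigma_0|$. The graded piece belonging to $\sigma_0$ is the tensor product of the complex of admissible faces of $\sigma_0$ with the complex of the barycentric subdivision of its link. It has $h\geq(|\sigma_0|-\ell)+(w-|\sigma_0|-1)$.
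\end{proof}

\subsection{Loops with trivial monodromy}

\begin{prop}\label{loops}
Let $b\in\partial\Sigma$. Let $\sL(b)$ be the complex of admissible systems of arcs from $b$ to $b$ which have trivial monodromy. Then $h(\sL(b))\geq g-c_0$.
\end{prop}

\begin{proof}
We need a larger family of complexes. Suppose given two disjoint finite subsets of $\partial\Sigma$:
\begin{itemize}
\item a nonempty set of \emph{targets} $b$, each with a lift $\tilde b\in P$;
\item a set of \emph{sources} $u$, each with a subset $S_u$ of the fibre $P_u$, and each lying on a boundary component which contains a target.
\end{itemize}
An arc is allowed if it has a lift joining some $\tilde b$ either to some $\tilde b'$, or to a point of some $S_u$. Let $Y$ be the complex of admissible systems of allowed arcs. Put $w:=2g+r'$, where $r'$ counts the boundary components containing a target.

Cutting along $\tau\in Y$ gives data of the same kind, with $w$ lowered by $|\tau|$. Indeed every new boundary component contains a corner of a target.

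For $1\leq m\leq|G|$ put $e_m:=|G|-m+\ell+1$. We show that $h(Y)\geq(w-e_m)/2$ under either of the following hypotheses.
\begin{itemize}
\item[$(\mathrm I_m)$] Some source has $|S_u|\geq m$.
\item[$(\mathrm{II}_m)$] Some source $u$ with $|S_u|=m-1$ is joined to a target $b$ by a boundary interval containing no other marked point, and the transport $x\in P_u$ of $\tilde b$ along this interval is not in $S_u$.
\end{itemize}
The proposition is the case $(\mathrm{II}_1)$, with one target, one source with $S_u=\emptyset$, and $w=2g+1$.

\smallskip
\emph{The case $(\mathrm I_{|G|})$.} Here $S_u=P_u$. Take as bad part the arcs which do not start at $u$. Each $Y_\tau$ is a complex as in Lemma \ref{depth}, so $h(Y)\geq w-e_{|G|}$ by \eqref{F1}. Since also $h(Y)\geq0$, we get $h(Y)\geq(w-e_{|G|})/2$.

\smallskip
\emph{The case $(\mathrm I_m)$ implies the case $(\mathrm{II}_m)$.} We use induction on $w$. Let $Y'$ be the complex obtained by adding $x$ to $S_u$. Then $h(Y')\geq(w-e_m)/2$. Call an arc starting at $u$ \emph{new} if its lift starts at $x$, and \emph{old} otherwise. Order the arcs at $u$ so that the last one is next to the interval leading to $b$.

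The bad part of a system consists of the arcs at $u$ from the first new one to the last old one, inclusive. It is empty if no new arc precedes an old one. A nonempty bad part $\tau$ has $|\tau|\geq2$. The complex $Y'_\tau$ is of type $Y$ on $\Sigma_\tau$, where the first corner of $u$ carries $S_u$, the last carries $\{x\}$, and the others carry $\emptyset$. A side of the first arc of $\tau$ joins the first corner to a target, and this arc is new. So $(\mathrm{II}_m)$ holds on $\Sigma_\tau$, and
\[
|\tau|+h(Y'_\tau)\geq|\tau|+\frac{w-|\tau|-e_m}{2}\geq\frac{w-e_m}{2}+1 .
\]
By \eqref{F2}, $h(Y'_\emptyset)\geq(w-e_m)/2$.

In a simplex of $Y'_\emptyset$ the new arcs come last. We can therefore slide their initial points along the interval from $u$ to $b$ without creating intersections. They become allowed arcs between targets, and the complement of the system is unchanged up to isotopy. This is a simplicial retraction $Y'_\emptyset\to Y$, so $h(Y)\geq h(Y'_\emptyset)$.

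\smallskip
\emph{The cases $(\mathrm I_m)$ and $(\mathrm{II}_m)$ imply the case $(\mathrm I_{m-1})$.} We may assume $|S_u|=m-1$. Form $Y'$ by adding any further point $x$ to $S_u$, and take the new arcs as bad part. Then $Y'_\emptyset=Y$. For $\tau\neq\emptyset$, a side of an arc of $\tau$ shows that $Y'_\tau$ satisfies $(\mathrm{II}_m)$. So $|\tau|+h(Y'_\tau)\geq(w-e_m+1)/2$. Now \eqref{F2} gives $h(Y)\geq(w-e_m-1)/2=(w-e_{m-1})/2$.
\end{proof}

\subsection{Ordered arcs}
Let $b_0\neq b_1$ be points of $\partial\Sigma$, with lifts $\tilde b_0,\tilde b_1$. As in \cite{wahl}, a system of arcs from $b_0$ to $b_1$ is \emph{ordered} if its anticlockwise order at $b_0$ is its clockwise order at $b_1$.

\begin{defin}
$\sO(\Sigma;b_0,b_1)$ is the complex of admissible ordered systems all of whose arcs lift to paths from $\tilde b_0$ to $\tilde b_1$. The pair $(b_0,b_1)$ is \emph{adjacent} if some interval of $\partial\Sigma$ from $b_0$ to $b_1$ lifts to a path from $\tilde b_0$ to $\tilde b_1$.
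\end{defin}

\begin{lemma}\label{adjacent}
If $(b_0,b_1)$ is adjacent, then $h(\sO(\Sigma;b_0,b_1))\geq g-c_0$.
\end{lemma}

\begin{proof}
We use induction on $g$. Shrink the interval to a point $b$. A system in $\sL:=\sL(b)$ has its ends linearly ordered at $b$, and $\sO:=\sO(\Sigma;b_0,b_1)$ becomes the subcomplex of nested systems. Let $\sL'\supset\sO$ be the subcomplex of systems in which no two arcs have interlaced ends.

Given $\sigma\in\sL$, remove repeatedly an arc which has both the first and the last end. Call what remains the bad part. Then $\sigma\in\sL'$ if and only if $\sigma^b\in\sL'$.

For a bad part $\tau\neq\emptyset$, the complex $\sL_\tau$ is the complex of ordered systems on $\Sigma_\tau$ between the first and the last corner of $b$. These corners are joined by a boundary interval made of sides of arcs of $\tau$, so they are adjacent. If $\tau\notin\sL'$, then $\Sigma_\tau$ has genus at least $g-|\tau|+1$, because two interlaced arcs together lower the genus by only $1$. By induction, $h(C(\sL)/C(\sL'))\geq g-c_0+1$. With Proposition \ref{loops} this gives $h(\sL')\geq g-c_0$.

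For a nonempty $\sigma\in\sL'$, a regular neighbourhood $N_\sigma$ of $\sigma$ is a disc with $|\sigma|$ holes, over which $P$ is trivial. Consider a nested system of essential, pairwise non-isotopic arcs in $N_\sigma$. Each complementary region in $N_\sigma$ borders on $\Sigma\setminus N_\sigma$, so the system is admissible. These systems form a subcomplex $\sO_\sigma\subset\sO$. It is a cone, whose apex is the arc surrounding all the holes. It increases with $\sigma$, and it contains $\sigma$ when $\sigma$ is nested.

By the acyclic carrier theorem, the identity of $C(\sO)$ extends to a chain map $C(\sL')\to C(\sO)$. Hence $h(\sO)\geq h(\sL')$.
\end{proof}

\begin{theo}\label{conn}
For all $b_0\neq b_1$ and all lifts, $h(\sO(\Sigma;b_0,b_1))\geq g-c_0-1$.
\end{theo}

\begin{proof}
We use induction on $-\chi(\Sigma)$; there is nothing to prove if $g=0$.

Choose $b_i'$ close to $b_i$, on the side where the order at $b_i$ begins, and lift it close to $\tilde b_i$. Let $\sO^2(\Sigma)$ be the complex of admissible systems which are the union of a simplex of $\sO(\Sigma;b_0,b_1)$ and a simplex of $\sO(\Sigma;b_0',b_1')$. Sliding $b_i'$ to $b_i$ retracts $\sO^2(\Sigma)$ onto $\sO(\Sigma;b_0,b_1)$. So it is enough to bound $h(\sO^2(\Sigma))$.

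Let $p_-,p_+$ be the endpoints of a small interval around $b_1'$, with lifts which make them adjacent. Let $K$ be the complex of admissible systems $\sigma\cup\tau$ with $\sigma\in\sO^2(\Sigma)$ and $\tau\in\sO(\Sigma;p_-,p_+)$.

Take first $\sigma$ as the bad part, so that $K_\sigma=\sO(\Sigma_\sigma;p_-,p_+)$. Lemma \ref{adjacent} applies if $\sigma=\emptyset$, and the induction hypothesis applies otherwise. By \eqref{F1}, $h(K)\geq g-c_0-1$.

Take next $\tau$ as the bad part, so that $K_\tau=\sO^2(\Sigma_\tau)$. By \eqref{F2} it suffices to prove the following.

\smallskip
\emph{Claim. Let $\tau\neq\emptyset$, and let $\bar g$ be the genus of $S:=\Sigma_\tau$. Then $h(\sO^2(S))\geq\bar g-c_0$.}
\smallskip

The point $b_1'$ lies on the boundary component $\partial_*$ of $S$ formed by the innermost arc of $\tau$ and the small interval. This component has trivial monodromy, and it contains none of $b_0,b_1,b_0'$.

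Put $d:=\bar g-c_0-1$, which we may assume nonnegative, and $F:=\sO(S;b_0,b_1)$. By induction, $h(F)\geq d$. Take the arcs from $b_0'$ to $b_1'$ as bad part in $\sO^2(S)$. Since they join different boundary components, induction gives $h(C(\sO^2(S))/C(F))\geq d+1$. It remains to show that every $d$-cycle $z$ of $F$ bounds in $\sO^2(S)$.

There is an embedded arc $t$ from $b_0'$ to $b_1'$ with the prescribed lift. Indeed, $P$ extends over a disc glued to $\partial_*$, and by pushing this disc along loops we reach every lift, because $P$ is connected. If a simplex of $F$ is disjoint from $t$, its union with $t$ is admissible, again because $\partial_*$ has trivial monodromy. So $z$ bounds if all its arcs miss $t$.

We reduce to this case by pushing arcs off $t$, in the manner of \cite{hatcher}. Represent $z$ as a cycle on finitely many actual arcs, such that the arcs of each simplex are disjoint. We may assume that the arcs cross $t$ transversally at distinct points. Let $a$ be the arc through the crossing nearest to $\partial_*$, and let $s\subset t$ be the segment from this crossing to $\partial_*$. Let $a'$ be obtained by pushing $a$ along $s$ and across $\partial_*$. It is again a vertex of $F$.

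Write $z=a*y+z_0$, where $z_0$ does not involve $a$. Let $S'$ be $S$ cut along $a$ and $s$. Let $F'$ be the complex of admissible systems on $S'$ which form with $a$ a simplex of $F$. Then $y$ is a $(d-1)$-cycle of $F'$, and $F'$ can be joined in $F$ both to $a$ and to $a'$.

In $F'$ take as bad part the arcs which precede $a$. The arcs which follow $a$ run between two corners which are adjacent, through a side of $a$. So Lemma \ref{adjacent} and \eqref{F1} give $h(F')\geq\bar g-1-c_0=d$. Hence $y=\partial y'$ in $F'$, and $(a-a')*y$ is, up to sign, the boundary of $(a-a')*y'$.

Thus $z$ is homologous to $a'*y+z_0$, which is a cycle on actual arcs having one crossing fewer with $t$. Repeating this step proves the Claim.
\end{proof}

\section{The spectral sequence of a new boundary component}

Let $\Sigma$ have genus $g$ and boundary components $\partial_1,\dots,\partial_r$, $r\geq1$, with base points $y_i\in\partial_i$. Let $E(\Sigma)$ be the finite set of isomorphism classes of connected $G$-coverings with a lift $\tilde y_i$ of each $y_i$. The group $\Ga(\Sigma)$ acts on it. For each $i$ there is a commuting action of $G$, which changes $\tilde y_i$.

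Let $\Sigma^+$ be obtained by removing a small disc near $y_1$. Call the new boundary component $\partial_*$ and its base point $y_*$, and let $t$ be a short arc from $y_1$ to $y_*$. We identify $\Sigma^+_t$ with $\Sigma$, and write $\Ga^+:=\Ga(\Sigma^+)$.

Fix $\theta\in G$, and let $E^\theta\subset E(\Sigma^+)$ consist of the coverings whose monodromy around $\partial_*$, measured at $\tilde y_*$, is $\theta$. Put
\[
C_\bullet:=\bigoplus_{P\in E^\theta}C\bigl(\sO_P(\Sigma^+;y_1,y_*)\bigr),
\]
where the subscript indicates the covering used. This is a complex of $\Ga^+$-modules with $C_0=\QQ\langle E^\theta\rangle$. By Theorem \ref{conn}, the spectral sequence
\begin{equation}\label{ss}
E^1_{p,j}=H_j(\Ga^+,C_p)\ \Longrightarrow\ \HH_{p+j}(\Ga^+,C_\bullet)
\end{equation}
converges to zero in total degrees at most $g-c_0-2$.

The group $\Ga^+$ acts transitively on the ordered systems $\sigma=(t_1,\dots,t_p)$ with connected complement, and the stabilizer of $\sigma$ is $\Ga(\Sigma^+_\sigma)$ \cite[Proposition 2.2]{wahl}. For $p\geq1$ the surface $\Sigma^+_\sigma$ has genus $g-p+1$. Besides $\partial_2,\dots,\partial_r$, it has a boundary component $\gamma_k$ between $t_k$ and $t_{k+1}$ for $1\leq k<p$, and a component $\gamma_0$ containing $\partial_1$ and $\partial_*$. As base points we take corners of $y_1$; on $\gamma_0$ we take the first corner.

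Let $E_\sigma\subset E^\theta$ be the set of coverings for which $\sigma$ is a simplex. Restriction identifies $E_\sigma$ with the subset of $E(\Sigma^+_\sigma)$ on which $\gamma_1,\dots,\gamma_{p-1}$ have trivial monodromy. Indeed, the lifts at the base points and the element $\theta$ determine the lifts at all other corners, and these determine the gluing. By Shapiro's lemma,
\[
E^1_{p,j}=H_j\bigl(\Ga(\Sigma^+_\sigma),\QQ\langle E_\sigma\rangle\bigr).
\]
The differential $E^1_{1,q}\to E^1_{0,q}$ is the map which adds a branch point with monodromy $\theta$. We denote it by
\[
\iota_\theta\colon H_q\bigl(\Ga(\Sigma),\QQ\langle E(\Sigma)\rangle\bigr)\longrightarrow H_q\bigl(\Ga^+,\QQ\langle E^\theta\rangle\bigr).
\]

\begin{prop}\label{lift}
Let $E_1(\Sigma)\subset E(\Sigma)$ consist of the coverings with trivial monodromy around $\partial_1$. For $q\leq g-c_0-2$, changing the lift $\tilde y_1$ acts trivially on $H_q(\Ga(\Sigma),\QQ\langle E_1(\Sigma)\rangle)$.
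\end{prop}

\begin{proof}
We use induction on $q$, for all surfaces and all choices of $\partial_1$. Take $\theta=1$, and restrict \eqref{ss} to the summand where $\partial_1$, equivalently $\gamma_0$, has trivial monodromy. Write $\iota:=\iota_1$.

Let $e$ be the averaging operator for the action on $\tilde y_1$ over $\Sigma$. Over $\Sigma^+$, let $e_*$ be the one for the action on $\tilde y_*$, and $e_\Delta$ the one for the diagonal action on $(\tilde y_1,\tilde y_*)$. Then $e_\Delta e_*=e_*e_\Delta$ and $e_\Delta\iota=\iota e$.

The diagonal action extends to $C_\bullet$. On $E^1_{p,j}$ it changes the lifts on all of $\gamma_0,\dots,\gamma_{p-1}$. For $p\geq2$ and $j=q-p+1$ it is therefore trivial, by induction. The term $E^\infty_{0,q}$ is zero. Applying $1-e_\Delta$ to the spectral sequence, we see that every class of $E^1_{0,q}$ killed by $e_\Delta$ is in the image of $\iota$.

We can glue a disc either to $\partial_*$ or to $\partial_1$. In both cases the inclusion of $\Sigma^+_t$ identifies the resulting surface with $\Sigma$. This gives two maps $f_*$ and $f_1$ from $E^1_{0,q}$ to $H_q(\Ga(\Sigma),\QQ\langle E_1(\Sigma)\rangle)$. The first forgets $\tilde y_*$ and the second forgets $\tilde y_1$, so
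\[
f_*\iota=f_1\iota=\mathrm{id},\qquad f_*e_*=f_*,\qquad f_1e_*=ef_1 .
\]

Suppose that $ez=0$. Then $e_\Delta(e_*\iota z)=0$, so $e_*\iota z=\iota z'$ for some $z'$. Applying $f_*$ gives $z'=z$, and applying $f_1$ gives $z'=ez=0$. Thus $e$ is injective, so it is the identity.
\end{proof}

When $\theta\neq1$ the covering does not extend over a disc glued to $\partial_*$. The next proof constructs a substitute for this operation.

\begin{prop}\label{inj}
The map $\iota_\theta$ is injective for every $\theta\in G$ and $q\leq g-c(G)$.
\end{prop}

\begin{proof}
For $p=|\sigma|\geq1$ the group $G^{p-1}$ acts on $E_\sigma$ by changing the lifts on $\gamma_1,\dots,\gamma_{p-1}$. Put
\[
C'_p:=\bigoplus_{|\sigma|=p}\QQ\langle E_\sigma\rangle^{G^{p-1}}\subset C_p .
\]
If we delete $t_k$, with $1<k<p$, the components $\gamma_{k-1}$ and $\gamma_k$ merge. Changing the lift on the merged component amounts to changing it on both by the same element. If we delete $t_1$ or $t_p$, we only forget a factor of $G^{p-1}$. So $C'_{\geq1}$ is a $\Ga^+$-invariant subcomplex of the quotient complex $C_{\geq1}=C_\bullet/C_0$, and $C'_1=C_1$.

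The map $\iota_\theta$ is the composition
\[
H_q(\Ga^+,C_1)\xrightarrow{\alpha}\HH_{q+1}(\Ga^+,C'_{\geq1})\xrightarrow{\alpha'}\HH_{q+1}(\Ga^+,C_{\geq1})\xrightarrow{\alpha''}H_q(\Ga^+,C_0).
\]
Recall that $q\leq g-c_0-3$. The map $\alpha''$ is injective because $\HH_{q+1}(\Ga^+,C_\bullet)=0$. By Proposition \ref{lift}, applied to $\Sigma^+_\sigma$, we have $H_j(\Ga^+,C_p/C'_p)=0$ for $p+j\leq g-c_0-1$. This includes total degree $q+2$, so $\alpha'$ is injective.

It remains to treat $\alpha$. For any single arc $t'$ from $y_1$ to $y_*$, the inclusion $\Sigma^+_{t'}\to\Sigma$ is a homotopy equivalence. For $P\in E_{t'}$, let $T(t',P)\in E(\Sigma)$ be the covering which agrees with $P$ on $\Sigma^+_{t'}$. The resulting map $T\colon C_1\to\QQ\langle E(\Sigma)\rangle$ is equivariant for $\Ga^+\to\Ga(\Sigma)$.

We claim that $T$ vanishes on $\partial C'_2$. Let $\sigma=(t_1,t_2)$, and let $\bar P$ be the sum of a $G$-orbit in $E_\sigma$. Such an orbit consists of one covering $Q$ of $\Sigma^+_\sigma$, with fixed lifts on $\gamma_0,\partial_2,\dots,\partial_r$, and with all $|G|$ choices of a lift on $\gamma_1$. These choices give all the ways of gluing $Q$ along $t_2$. So $T(t_1,\bar P)$ is the sum of all the $|G|$ extensions of $Q$ along the inclusion $\Sigma^+_\sigma\to\Sigma$. The same description applies to $T(t_2,\bar P)$. This proves the claim.

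Hence $T$ induces a map $\HH_{q+1}(\Ga^+,C'_{\geq1})\to H_q(\Ga(\Sigma),\QQ\langle E(\Sigma)\rangle)$. Its composition with $\alpha$ is the isomorphism of Shapiro's lemma, so $\alpha$ is injective.
\end{proof}

\section{Coverings with many branch points}

\subsection{Hurwitz spaces}
Let $\Sigma$ be a surface with nonempty boundary, with finitely many base points, at least one on each boundary component. Let $\Hur(\Sigma)$ be the space of the following data:
\begin{itemize}
\item a finite set $S$ in the interior of $\Sigma$;
\item a $G$-covering, possibly disconnected, branched at most over $S$;
\item a point of the covering above each base point and above each point of $S$.
\end{itemize}
The \emph{colour} of $s\in S$ is the local monodromy $\theta\in G$ at the chosen point $\tilde s$ above it. Then $\Hur(\Sigma)$ is a covering space of the space $\Conf(\Sigma)$ of finite subsets coloured by $G$.

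A path from a base point to $s$ lifts to a path ending at some $a\tilde s$. We call $a\langle\theta\rangle$ the \emph{label} of $s$ along this path. Labels lie in the finite $G$-set
\[
X:=\coprod_{\theta\in G}G/\langle\theta\rangle .
\]
The monodromy around $s$ is given by the surjective map $m\colon X\to G$, $a\langle\theta\rangle\mapsto a\theta a^{-1}$. The operation $\xi\triangleright\eta:=m(\xi)\eta$ makes $X$ a rack, with $\xi\triangleright\xi=\xi$. Its components are the colours.

For a disc $D$ with one base point, $\Hur(D)$ is the Hurwitz space of the rack $X$. We use the following result \cite[Theorem 1.4.2]{LL1}, which holds for every finite rack.

\begin{theo}[Landesman--Levy]\label{LL}
There are constants $I,J$ with the following property. Let $Z$ be a component of $\Hur(D)$ whose labels generate $X$, and which has more than $Ij+J$ points of each colour. Then $H_j(Z)$ maps isomorphically to the $j$-th homology of the corresponding component of $\Conf(D)$.
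\end{theo}

Call \emph{block} a group of $|G|$ consecutive points with the same label. Its total monodromy is trivial, so it can be moved around without affecting the rest of the covering. Let $\omega\in\pi_0\Hur(D)$ consist of two blocks with label $\xi$ for each $\xi\in X$. The class $\omega$ is central and $G$-invariant.

Inserting $\omega$ near the base point $y_1$ defines self-maps of $\Hur(\Sigma)$ and $\Conf(\Sigma)$. Up to homotopy, it could be inserted near any other point of $\partial_1$. Let $\Hur_\infty(\Sigma)$ and $\Conf_\infty(\Sigma)$ be the mapping telescopes. The components of $\Conf_\infty(\Sigma)$ are indexed by $\ZZ^G$.

Let $\As$ be the group with generators $\xi\in X$ and relations $\xi\eta=(\xi\triangleright\eta)\xi$. Its abelianization is $\ZZ^G$, and $\pi_0\Hur_\infty(D)=\As$. The kernel of $\As\to G$ is central, so the commutator subgroup of $\As$ is finite by Schur's theorem. Thus $\pi_0\Hur_\infty(D)\to\ZZ^G$ has finite fibres.

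\subsection{The rack complex}
For a $\QQ[\As]$-module $N$, put $K_p(N):=\QQ\langle X^p\rangle\otimes N$, with differential
\begin{multline*}
d(\xi_1,\dots,\xi_p;\nu)=\sum_{k=1}^p(-1)^k\Bigl[(\xi_1,\dots,\widehat{\xi_k},\dots,\xi_p;\nu)\\
-(\xi_1,\dots,\xi_{k-1},\xi_k\triangleright\xi_{k+1},\dots,\xi_k\triangleright\xi_p;\xi_k\nu)\Bigr].
\end{multline*}
The next lemma is due to Etingof and Gra\~na \cite{EG}; we include the short proof.

\begin{lemma}\label{rack}
Suppose that $N$ is a direct sum of modules on which $\As$ acts through finite groups. Then the natural projection induces isomorphisms $H_p(K(N))\cong\QQ\langle(X/G)^p\rangle\otimes N_{\As}$.
\end{lemma}

\begin{proof}
The group $\As$ acts diagonally on $K:=K(N)$. For a chain $v$ we have $d(\xi,v)=\xi v-v-(\xi,dv)$. So the action on homology is trivial, and $K\to K_{\As}$ is a quasi-isomorphism. By the same formula, on $(K_p)_{\As}=(\QQ\langle X\rangle\otimes K_{p-1})_{\As}$ the differential is $-1\otimes d$. Hence
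\[
H_p(K)=(\QQ\langle X\rangle\otimes H_{p-1}(K))_{\As}=\QQ\langle X/G\rangle\otimes H_{p-1}(K)
\]
for $p\geq1$, while $H_0(K)=N_{\As}$.
\end{proof}

\subsection{The stable homology}
The following proposition is close to results of \cite{LL2} on Hurwitz modules. We derive the form we need from Theorem \ref{LL}.

\begin{prop}\label{fibre}
Each component of $\Hur_\infty(\Sigma)$ maps to the corresponding component of $\Conf_\infty(\Sigma)$ by a rational homology equivalence.
\end{prop}

\begin{proof}
Adding a base point replaces $\Hur(\Sigma)$ by $|G|$ copies of itself, compatibly with $\omega$. So the statement does not depend on the base points, and for a disc it follows from Theorem \ref{LL}.

In general, choose disjoint arcs $\alpha_1,\dots,\alpha_\rho$ which cut $\Sigma$ into a disc $D$ and avoid the place where $\omega$ is inserted. Add their initial points to the base points. Both corners of each initial point are base points of $D$.

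Stratify $\Hur(\Sigma)$ by the numbers $p_i$ of points of $S$ on $\alpha_i$. Label these points by paths running along a fixed side of $\alpha_i$, called the positive side. The stratum is a co-oriented submanifold of codimension $p=\sum p_i$. It is homotopy equivalent to $X^{p_1}\times\dots\times X^{p_\rho}\times\Hur(D)$. After inverting $\omega$ we get a spectral sequence
\[
E^1_{p,j}=\bigoplus_{\sum p_i=p}\QQ\langle X^{p_1}\times\dots\times X^{p_\rho}\rangle\otimes N_j\ \Longrightarrow\ H_{p+j}(\Hur_\infty(\Sigma)),
\]
where $N_j:=H_j(\Hur_\infty(D))$. The differential $d^1$ is the alternating sum, over the points lying on the arcs, of the difference between pushing the point off to the two sides.

Suppose that a single point with label $\xi$ lies on $\alpha_i$. Pushing it to the positive or to the negative side gives operators $s^\pm_{i,\xi}$ on $N_j$, which insert a point near $\partial D$. They are invertible, since $\omega$ can be inserted at the same place and contains the label $\xi$. Put $\phi_{i,\xi}:=s^+_{i,\xi}(s^-_{i,\xi})^{-1}$. Operators belonging to different arcs commute.

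We change coordinates on $E^1$. In place of the class in $N_j$, we record the class $\nu\in N_j$ obtained after pushing all the points off the arcs to the negative side. Let $\xi_1,\xi_2,\dots$ be the labels on $\alpha_i$. Pushing the $k$-th point to the negative side changes neither $\nu$ nor the other labels. Pushing it to the positive side replaces $\nu$ by $\phi_{i,\xi_k}\nu$. It leaves the earlier labels unchanged, and replaces each later label $\eta$ by $m(\xi_k)^{\pm1}\eta$. We choose the positive side so that the exponent is $+1$.

Two points can be pushed off in either order, so the $\phi_{i,\xi}$ satisfy the relations of $\As$. Thus $N_j$ is a module over $\As^\rho$, and $E^1_{\bullet,j}$ is obtained by applying $K$ once for each arc.

By the case of the disc, $N_j$ is the sum over $\mathbf n\in\ZZ^G$ of the spaces $\QQ\langle\Pi_{\mathbf n}\rangle\otimes B_{j,\mathbf n}$. Here $B_{j,\mathbf n}$ is the $j$-th homology of the component $\mathbf n$ of $\Conf_\infty(D)$, and $\Pi_{\mathbf n}$ is the finite set of components of $\Hur_\infty(D)$ above it. On $\Conf(D)$ the two insertions are homotopic, so $\As^\rho$ acts only on $\Pi_{\mathbf n}$. Lemma \ref{rack} gives
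\[
E^2_{p,j}=\bigoplus_{\sum p_i=p}\ \bigoplus_{\mathbf n}\ \QQ\langle(X/G)^p\rangle\otimes\QQ\langle\Pi_{\mathbf n}/\As^\rho\rangle\otimes B_{j,\mathbf n}.
\]
Taking $p=j=0$ shows that the orbits in $\Pi_{\mathbf n}$ are the components of $\Hur_\infty(\Sigma)$.

For $\Conf_\infty(\Sigma)$ the same computation applies, with $\Pi_{\mathbf n}$ replaced by a point. So each component of $\Hur_\infty(\Sigma)$ induces an isomorphism on $E^2$.
\end{proof}

Let $\sD$ be the group of diffeomorphisms of $\Sigma$ which are the identity on a collar of the boundary. We insert $\omega$ in this collar. We have $B\sD\simeq B\Ga(\Sigma)$, and $E(\Sigma)\hq\sD$ is a union of components of $\Hur(\Sigma)\hq\sD$. The component of $P\in E(\Sigma)$ is $B\Ga_P$.

\begin{cor}\label{dies}
If $z\in H_q(\Ga_P)$ maps to zero in $H_q(\Ga(\Sigma))$, then $\omega^kz=0$ in $H_q(\Hur(\Sigma)\hq\sD)$ for some $k\geq1$.
\end{cor}

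\begin{proof}
We first show that $\Ga(\Sigma)$ acts trivially on $\pi_0\Hur_\infty(\Sigma)$. Let $\gamma$ be a simple closed curve. Given a point of $\Hur(\Sigma)$, insert $\omega$ and move it next to $\gamma$. Since $\omega$ contains every label and $m$ is surjective, we can push one of its points across $\gamma$ so that the monodromy along $\gamma$ becomes trivial. The Dehn twist along $\gamma$ fixes the resulting point of $\Hur(\Sigma)$. Dehn twists generate $\Ga(\Sigma)$, so the assertion follows.

By Proposition \ref{fibre}, the homology of each component of $\Hur_\infty(\Sigma)\hq\sD$ now injects into that of $\Conf_\infty(\Sigma)\hq\sD$. The image of $z$ there factors through $H_q(B\sD)$, so it is zero.
\end{proof}

We shall need to number the new branch points. Let $W$ be the group of all colour-preserving permutations of the points of $\omega^k$.

\begin{lemma}\label{perm}
For $k\geq1$, every element of $W$ is induced by a loop in $\Hur(D)$ based at $\omega^k$.
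\end{lemma}

\begin{proof}
Arrange the points with equal labels consecutively. Since $\xi\triangleright\xi=\xi$, half twists permute them arbitrarily.

Let $\eta\in X$ and $a\in G$ with $a\eta\neq\eta$. Carrying a block around a point with monodromy $a$ changes its label by $a$ or $a^{-1}$, according to the direction, and changes nothing else. So we can turn one block with label $\eta$ into a block with label $a\eta$, turn one block with label $a\eta$ into a block with label $\eta$, and exchange their places. This is a loop.

Its permutation moves only one of the two or more blocks with label $\eta$. Conjugating a suitable transposition by it gives a transposition of a point with label $\eta$ and a point with label $a\eta$. These transpositions, together with the previous ones, generate $W$.
\end{proof}

\section{The main theorem}

The following lemma allows us to pass between boundary components and punctures.

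\begin{lemma}\label{central}
Let $1\to\ZZ^n\to\hat\Ga\to\bar\Ga\to1$ be a central extension. Let $\hat\Lambda\subset\hat\Ga$ have finite index, and let $\bar\Lambda\subset\bar\Ga$ be its image. Denote by $\hat K_j$ and $\bar K_j$ the kernels of $H_j(\hat\Lambda)\to H_j(\hat\Ga)$ and of $H_j(\bar\Lambda)\to H_j(\bar\Ga)$. If $\hat K_j=0$ for $j<q$, then $\hat K_j\to\bar K_j$ is an isomorphism for $j\leq q$.
\end{lemma}

\begin{proof}
Write $\QQ\langle\hat\Ga/\hat\Lambda\rangle=\QQ\oplus\hat V$ and $\QQ\langle\bar\Ga/\bar\Lambda\rangle=\QQ\oplus\bar V$. Then $\hat K_j=H_j(\hat\Ga,\hat V)$ and $\bar K_j=H_j(\bar\Ga,\bar V)$. The group $\ZZ^n$ acts on $\hat V$ through a finite group, with coinvariants $\bar V$. So the Hochschild--Serre spectral sequence has the form $\bar K_j\otimes\bigwedge^i\QQ^n\Rightarrow\hat K_{i+j}$. Therefore the first nonzero $\bar K_j$ and the first nonzero $\hat K_j$ occur in the same degree, and they are isomorphic.
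\end{proof}

\subsection{Surfaces with boundary}

\begin{proof}[Proof of Theorem \ref{technical}]
Fix $g$. We use induction on $q\leq g-c(G)$, for all numbers of boundary components and all coverings at once. The case $q=0$ is clear.

Let $z\in H_q(\Ga_P)$ map to zero in $H_q(\Ga(\Sigma))$, and choose $k$ as in Corollary \ref{dies}. Let $n$ be the number of points of $\omega^k$, and number them.

The numberings of the branch points with this sequence of colours form a Galois covering, with group $W$, of the relevant part of $\Hur(\Sigma)\hq\sD$. Inserting the numbered configuration $\omega^k$ gives a class $\bar z$ on this covering, which lifts $\omega^kz=0$. By Lemma \ref{perm}, $\bar z$ is $W$-invariant. The invariants inject into the homology of the quotient, so $\bar z=0$.

Let $\hat\Sigma$ be $\Sigma$ with small discs around the $n$ points removed. The insertion of $\omega^k$ gives a covering $\hat P\in E(\hat\Sigma)$ and a class $\hat z\in H_q(\Ga_{\hat P})$. This class is obtained from $z$ by applying $n$ maps $\iota_\theta$, each followed by a change of the new lift. All the surfaces involved have genus $g$. By Proposition \ref{inj}, it is enough to show that $\hat z=0$.

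Apply Lemma \ref{central} to $\Ga_{\hat P}\subset\Ga(\hat\Sigma)$ and to the central subgroup generated by the $n$ new boundary twists. These twists change the lifts on the new boundary components by the local monodromies. So $\bar\Lambda$ is the stabilizer of the branched covering with its chosen points above the $n$ numbered branch points. In other words, $B\bar\Lambda$ is the component which carries $\bar z$, and $\hat z$ maps to $\bar z$.

The class $\hat z$ lies in $\hat K_q$, since $z$ maps to zero in $H_q(\Ga(\Sigma))$. By induction, $\hat K_j=0$ for $j<q$. So $\hat K_q\to\bar K_q$ is injective, and $\hat z=0$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{main}]
The rational homology of $\fN$ is that of the stabilizer $\Lambda\subset\Ga^n_{g,r}$ of the corresponding covering.

Suppose that $n+r\geq1$. Replacing the punctures by boundary components gives a central extension $\Ga_{g,r+n}\to\Ga^n_{g,r}$. Choose lifts of base points on all the boundary components, to obtain a covering $P$ as in Theorem \ref{technical}. Then $\Lambda$ contains the image $\bar\Lambda$ of $\Ga_P$. By Theorem \ref{technical} and Lemma \ref{central}, the composition of the surjections
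\[
H_q(\bar\Lambda)\longrightarrow H_q(\Lambda)\longrightarrow H_q(\Ga^n_{g,r})
\]
is injective for $q\leq g-c(G)$. So both maps are isomorphisms.

Suppose that $n=r=0$. We may assume $g\geq c(G)\geq3$. The previous case applies to the preimage $\Lambda^1\subset\Ga^1_g$ of $\Lambda$. The fibres of the universal curve have nonzero Euler characteristic. So the transfer gives compatible sections of $H_q(\Lambda^1)\to H_q(\Lambda)$ and of $H_q(\Ga^1_g)\to H_q(\Ga_g)$. Hence $H_q(\Lambda)\to H_q(\Ga_g)$ is injective as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The map from $G^{2g+n}$ to its set of orbits induces the asserted homomorphism, and it commutes with stabilization. On the orbit of a vector whose entries generate $H\subset G$, it is an isomorphism by Theorem \ref{main} for the group $H$, since $c(H)\leq c(G)$. The last assertion follows from \eqref{harer}.
\end{proof}

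\begin{rem}
If the branch points are not labelled, a component is the quotient of some $\fN$ by a group of permutations of the $n$ points. For $q\leq g-c(G)$, its homology is then the space of coinvariants of $H_q(\fM^n_{g,r})$ under this group.
\end{rem}

\section{Optimality of the slope}

We prove Proposition \ref{sharp}. Let $g=2d+1$ with $d\geq1$. The second assertion follows from the first by Lemma \ref{central}, applied to $\Ga^1_{g,1}\to\Ga^2_g$.

Let $\mathcal R$ be the moduli stack of connected \'etale double coverings of curves of genus $g$. Let $\pi\colon\sC\to\mathcal R$ be the universal base curve, and $\sC^k$ its fibre powers. Let $L$ be the sign local system on $\sC$, so that $L\otimes L=\QQ$, and let $L_i$ be its pull-back from the $i$-th factor.

\subsection{Reduction to a relation}
On a closed surface $\Sigma$, the double coverings branched at $x_1$ and $x_2$ form the set $\mathcal T$ of classes in $H_1(\Sigma,\{x_1,x_2\};\FF_2)$ with nonzero boundary. Each $\nu\in H^1(\Sigma,\{x_1,x_2\};\FF_2)$ gives a function $(-1)^\nu$ on $\mathcal T$.

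Such a $\nu$ is an \'etale double covering $\eta\in H^1(\Sigma,\FF_2)$ together with a bijection between its fibres over $x_1$ and $x_2$. The two bijections give opposite functions. Hence, equivariantly,
\[
\QQ^{\mathcal T}=\bigoplus_\eta L_{\eta,x_1}\otimes L_{\eta,x_2},
\]
and $\eta=0$ gives the constants. If $\fN$ is the component in question and $\Delta\subset\sC^2$ is the diagonal, then
\[
H^*(\fN)=H^*(\fM^2_g)\oplus H^*(\sC^2\setminus\Delta,L_1\otimes L_2).
\]

Let $\delta_{ij}\in H^2(\sC^k,L_i\otimes L_j)$ be the class of the diagonal $x_i=x_j$. By the Gysin sequence, the second summand is nonzero in degree $g=2d+1$ if there is a class
\[
0\neq\beta\in H^{2d}(\sC)\qquad\text{with}\qquad\delta_{12}\,\beta=0 .
\]

\subsection{The relation}
We adapt a standard way of producing tautological relations from the vanishing of an exterior power; compare \cite{RW}.

We have $R\pi_*L=V[-1]$, with $V$ of rank $2g-2$. So
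\[
H^{2g}(\sC^{2g},L_1\otimes\dots\otimes L_{2g})=H^0(\mathcal R,V^{\otimes2g}).
\]
The classes invariant under permutation of the points correspond to $\bigwedge^{2g}V=0$. Therefore the sum of the products $\prod\delta_{ij}$, over all perfect matchings of $\{1,\dots,2g\}$, is zero.

Since $2g=2+4d$, we can pull this relation back to $\sC^{2+d}$, by repeating each of the last $d$ points four times. We then push it forward to $\sC^2$. Each matching becomes a graph with two legs and $d$ vertices of valence four. By parity, the two legs lie in the same component.

The self-intersection of the diagonal is $-\psi$. So a component with $v$ vertices and no legs contributes $(-1)^{v+1}\pi_*\psi^{v+1}$. The component with the legs, if it has $v$ vertices, contributes $(-\psi)^v\delta_{12}$. Put
\[
\mathsf A(t)=\sum_v\mathsf A_vt^v:=\sum_v\frac{(4v-1)!!}{v!}t^v,\qquad
\mathsf B(t)=\sum_v\mathsf B_vt^v:=\sum_v\frac{(4v+1)!!}{v!}t^v,
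\]
with $(-1)!!=1$, and write $\log\mathsf A=\sum a_vt^v$. The connected graphs without legs are counted by $\log\mathsf A$, and those with two legs by $\mathsf B/\mathsf A$.

In terms of the classes $\kappa_v=\pi^*\pi_*\psi^{v+1}+\psi^v$ on $\fM^1_g$, the relation therefore reads $\delta_{12}\beta=0$, where $\beta$ is the part of complex degree $d$ of
\[
\exp\Bigl(-\sum_{v\geq1}a_v\kappa_v\Bigr)\,\mathsf B(\psi).
\]
Pull-back from $\fM^1_g$ to $\sC$ is injective. So it remains to show that $\beta\neq0$ on $\fM^1_g$.

\subsection{Non-vanishing}
A class on $\overline{\fM}{}^1_g$ which vanishes on $\fM^1_g$ is a push-forward from the normalized boundary, where $\lambda_g\lambda_{g-1}$ vanishes. So it suffices to prove that
\[
I:=\int_{\overline{\fM}{}^1_g}\beta\,\kappa_d\,\lambda_g\lambda_{g-1}\neq0 .
\]

We use two known formulas. The first is Faber's intersection number formula \cite{BS}: there is a constant $C_g\neq0$ such that
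\[
\int_{\overline{\fM}{}^n_g}\psi_1^{k_1}\cdots\psi_n^{k_n}\lambda_g\lambda_{g-1}=C_g\frac{(2g+n-3)!}{\prod_i(2k_i-1)!!}
\]
when $\sum k_i=g-2+n$ and all $k_i\geq1$. By the string equation it still holds if one $k_i$ is zero. The second formula \cite{KMZ} is
\[
\exp\Bigl(-\sum a_v\kappa_v\Bigr)=\sum_{k\geq0}\frac1{k!}\,p_{k*}\prod_{j=2}^{k+1}\psi_j\bigl(1-\mathsf A(\psi_j)\bigr),
\]
where $p_k$ forgets $k$ points. It holds for arbitrary $a_v$. Differentiating it with respect to $a_d$ shows that multiplication by $\kappa_d$ adds one more point, with the factor $\psi^{d+1}\mathsf A(\psi)$.

Put
\[
f_k:=\sum_v\frac{\mathsf A_v\,z^{2v+2k+1}}{(2v+2k+1)!!},\qquad f:=\sum_v\frac{\mathsf B_v\,z^{2v-1}}{(2v-1)!!},\qquad y:=f_0 .
\]
We combine the two formulas, using $\sum_k\frac{(2g+k-1)!}{k!}(1-x)^k=(2g-1)!\,x^{-2g}$ with $x=y/z$. This gives
\[
I=C_g\,(2g-1)!\ \Res_{z=0}\ f\,f_d\,y^{-2g}\,z\,dz .
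\]

Lagrange inversion, applied to $z=y\sqrt{1-2y^2}$, shows that
\[
z^2=y^2-2y^4,\qquad\frac{y^3}3=\sum_v\frac{\mathsf B_v\,z^{2v+3}}{(2v+3)!!}.
\]
Thus $z\,dz=(y-4y^3)\,dy$ and $f=\bigl(\frac1z\frac d{dz}\bigr)^2(y^3/3)$. It follows that
\[
f\,z\,dz=d\Bigl(\frac y{1-4y^2}\Bigr),\qquad f_k(y)=\int_0^yf_{k-1}(x)\,(x-4x^3)\,dx .
\]
So $f_d$ is an odd polynomial in $y$ of degree $4d+1=2g-1$. It satisfies $f_d'(\pm\frac12)=0$, and it is positive on $(0,\frac12]$.

The rational form $f_d\,y^{-2g}\,d\bigl(y/(1-4y^2)\bigr)$ has poles only at $0$ and $\pm\frac12$. By the residue theorem and integration by parts, its residue at $0$ is
\[
\sum_{\pm}\Res_{y=\pm1/2}\ \frac y{1-4y^2}\,\bigl(f_d\,y^{-2g}\bigr)'\,dy=g\,4^g\,f_d(\tfrac12)>0 .
\]
Hence $I\neq0$, and Proposition \ref{sharp} is proved. \qed

\end{document}
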